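# Critical percolation clusters converge to the CRT under the triangle condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider bond percolation on a unimodular transitive graph, such as a Cayley graph, that satisfies the triangle condition. We prove that a large critical cluster, rescaled by the square root of its size, converges in the Gromov–Hausdorff–Prokhorov sense to a multiple of the Brownian continuum random tree. This holds for both the graph distance and the effective resistance. We compare these distances with the distance in the tree of bridges of the cluster, using a stationary chain that runs along the spine of an infinite cluster. The proof also constructs the incipient infinite cluster and gives exact first-order asymptotics for the susceptibility, the volume and the intrinsic radius.

*MSC 2020.* 60K35, 60J80, 82B43.

*Keywords.* Percolation, triangle condition, continuum random tree, incipient infinite cluster, nonamenable graphs.

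## 1. Introduction

Let $G=(V,E)$ be an infinite, connected, vertex-transitive simple graph of finite degree $\Delta$, with a distinguished vertex $o$. We assume that $G$ is *unimodular*. This means that the mass transport principle $\sum_x f(o,x)=\sum_x f(x,o)$ holds for every $f\ge0$ invariant under the diagonal action of the automorphisms. All Cayley graphs and all amenable transitive graphs are unimodular [LP16]. Under $\mathbb P_p$, edges are open independently with probability $p$. We write $K_v$ for the open cluster of $v$, viewed as a graph, and $|K_v|$ for its number of vertices. Set $K=K_o$ and $\chi=\chi(p)=\mathbb E_p|K|$, and let $p_c$ be the critical probability.

When $G$ grows fast enough, critical clusters are expected to resemble critical branching processes. The standard criterion for this is the *triangle condition* of Aizenman and Newman [AN84]. In terms of the matrix $\tau(x,y)=\mathbb P_{p_c}(x\leftrightarrow y)$, it reads
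$$\tau^3(o,o)=\sum_{x,y}\tau(o,x)\tau(x,y)\tau(y,o)<\infty. \tag{T}$$
It implies $\chi\asymp(p_c-p)^{-1}$ [AN84], $\mathbb P_{p_c}(|K|\ge n)\asymp n^{-1/2}$ [BA91] and $\mathbb P_{p_c}(\mathsf{Rad}(K)\ge r)\asymp r^{-1}$ [KN09], where $\mathsf{Rad}(K)$ is the largest graph distance from $o$ inside $K$. See [Hu22] for a treatment on general graphs. These estimates hold up to constants and do not determine the shape of a large cluster. For branching processes, that shape is Aldous' Brownian continuum random tree (CRT) [Al93].

Much more is known on $\mathbb Z^d$ in high dimensions. The lace expansion gives exact volume asymptotics [HS00] and the incipient infinite cluster (IIC) [HJ04]. Chatterjee, Chinmay, Hanson and Sosoe [CCHS25] proved that the distance and the resistance between two far points are proportional to the number of pivotal edges. Blanc-Renaudie and Hutchcroft [BH26] recently proved convergence of the cluster to the CRT, together with its spatial embedding; see also [CCHS26, CCFK26]. These works use the Euclidean structure, through the lace expansion or the decay $|x|^{2-d}$ of the two-point function. Branching behaviour is also expected on every nonamenable transitive graph [Hu20b]. To our knowledge, however, the scaling limit was not known even for Cayley graphs of general hyperbolic groups.

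We show that the triangle condition alone implies convergence to the CRT.

**Large critical clusters.** Let $\mathcal K_n$ have the law of $K$ under $\mathbb P_{p_c}(\,\cdot\mid |K|\ge n)$. It is rooted at $o$ and carries the uniform probability measure on its vertices. Write $d$ for its graph distance and $R$ for its effective resistance with unit conductances. Let $\mathcal T_{\mathbf e}$ be the CRT coded by a normalized Brownian excursion $\mathbf e$, and let $c\cdot\mathcal T_{\mathbf e}$ be the same tree with distances multiplied by $c$.

**Theorem 1.** *Let $G$ be a unimodular transitive graph satisfying (T). There are constants $\kappa,\sigma\in(0,\infty)$ and $1\le c_{\rm res}\le c_{\rm geo}<\infty$ such that, with $c_{\rm tree}=2\kappa/\sigma$,*
$$\Big(\mathcal K_n,\frac{d}{\sqrt{|\mathcal K_n|}}\Big)\xrightarrow[n\to\infty]{(d)}c_{\rm tree}\,c_{\rm geo}\cdot\mathcal T_{\mathbf e},\qquad \Big(\mathcal K_n,\frac{R}{\sqrt{|\mathcal K_n|}}\Big)\xrightarrow[n\to\infty]{(d)}c_{\rm tree}\,c_{\rm res}\cdot\mathcal T_{\mathbf e},$$
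*jointly, for the rooted Gromov–Hausdorff–Prokhorov topology.*

The constants are expressed in (7), (9) and (15) through non-intersection probabilities of independent IICs.

**Examples.**

- **Hyperbolic groups.** Condition (T) holds on nonamenable Gromov hyperbolic transitive graphs [Hu19]. The theorem thus covers every Cayley graph of a non-elementary hyperbolic group, and the regular tessellations of the hyperbolic plane.
- **Other nonamenable graphs.** It also holds on the product of a regular tree of degree at least $3$ with any Cayley graph [Hu20a], and on highly nonamenable graphs [Sc01]. A recent preprint [OA26] proves $p_c<p_{2\to2}$, which implies (T), on every nonamenable quasi-transitive graph. Combined with that result, which our proofs do not use, Theorem 1 applies to *every Cayley graph of every finitely generated nonamenable group*.
- **Euclidean lattices.** Condition (T) holds on $\mathbb Z^d$ for $d\ge11$, and on sufficiently spread-out lattices for $d>6$ [HS90, FH17]. Here we obtain another proof of the convergence of the intrinsic geometry in [BH26].

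**Applications.** We also replace the classical estimates by exact asymptotics, and show that three usual constructions of the IIC converge and agree.

**Theorem 2.** *Under the assumptions of Theorem 1,*
$$\chi(p)\underset{p\uparrow p_c}{\sim}\frac{p_c}{\kappa\,(p_c-p)},\qquad \mathbb P_{p_c}(|K|\ge n)\sim\frac1\sigma\sqrt{\frac2{\pi n}},\qquad \mathbb P_{p_c}(\mathsf{Rad}(K)\ge r)\sim\frac{2\kappa\, c_{\rm geo}}{\sigma^2\,r}.$$
*Moreover, there is a probability measure $\mathbf I_o$ on $\{0,1\}^E$ such that, for every cylinder event $A$,*
$$\mathbf I_o(A)=\lim_{p\uparrow p_c}\frac{\mathbb E_p[\,|K|\mathbb 1_A]}{\chi(p)}=\lim_{n\to\infty}\mathbb P_{p_c}(A\mid |K|\ge n)=\lim_{r\to\infty}\mathbb P_{p_c}(A\mid \mathsf{Rad}(K)\ge r).$$

A scaling limit for the random walk on $\mathcal K_n$ follows in Section 5.2.

**Strategy of the proof and organization of the paper.** We follow the work of Curien, Haas and Kortchemski on random dissections [CHK15] in comparing a graph with an underlying tree. In their setting, the ratio of the two distances is the mean increment of a stationary chain along the spine of the infinite tree, so that the scaling constant factors as $c_{\rm tree}\,c_{\rm geo}$.

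Our tree is the tree of bridges of the cluster (Section 2). It is not a Galton–Watson tree, because its branches must avoid one another in $G$. A chain along the spine must therefore remember its entire past.

In Section 3 we build a chain on *pairs* of configurations. A step exchanges a finite piece between the two, and this makes a restricted product measure stationary. Stationarity gives a zero–one law, and hence uniqueness of the IIC. This is the main new step. It is modelled on Hopf's argument as used for conformal densities [Su79], and is close in spirit to the indistinguishability theorem of Lyons and Schramm [LS99]. Uniqueness implies that neighbouring large clusters interact only through a constant factor, and the law of large numbers along the spine follows.

In Section 4 we identify the limit for $p<p_c$ by the method of moments, in the tradition of the tree-graph bounds of [AN84]. Tightness uses an argument of Kozma and Nachmias [KN09]. We pass to $p_c$ by the relative entropy method of Dewan and Muirhead [DM23], following [Hu22]. Section 5 contains the applications.

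## 2. The tree of bridges and marked clusters

### 2.1. The tree of bridges

A *bridge* of a finite connected graph is an edge whose removal disconnects it. The *beads* are the components left when all bridges are removed. By Menger's theorem, two vertices lie in the same bead exactly when they are joined by two edge-disjoint paths. Contracting the beads gives the *tree of bridges*. The distance $N(x,y)$ in this tree counts the bridges separating $x$ from $y$, and $N\le R\le d$.

We fix $\lambda_1,\lambda_2,\lambda_3\ge0$, with sum $|\lambda|$, and set $\rho=\lambda_1N+\lambda_2d+\lambda_3R$. This pseudometric has two properties.

- **(D1)** Each bridge has length $|\lambda|$. If $a$ is an endpoint of a bridge separating $x$ from $y$, then $\rho(x,y)=\rho(x,a)+\rho(a,y)$.
- **(D2)** The value $\rho(x,y)$ is the same in any connected subgraph containing all simple paths from $x$ to $y$.

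### 2.2. Marked clusters

From now on (T) holds. We write $B_L(v)$ for the ball of radius $L$ around $v$ in $G$, and $B_L=B_L(o)$. A connection *off* a set $S$ uses no vertex of $S$. The letter $C$ denotes constants that do not depend on $p$. Unspecified limits are taken as $p\uparrow p_c$. We set $\beta=p/(1-p)$ and $\beta_c=p_c/(1-p_c)$.

Besides the Harris and BK inequalities and Russo's formula, we use the following results.

- The function $\chi$ is finite and continuous on $[0,p_c)$ and tends to infinity at $p_c$ [AN84, DT16].
- For $p<p_c$ and $k\geq1$, we have $\mathbb E_p|K|^k\le(2k-3)!!\,\chi^{2k-1}$ [AN84].
- Condition (T) implies $\tau^3(o,v)\to0$ as $v\to\infty$ [Ko11].

Condition (T) gives $p_c<1$ and $\sum_z\tau(o,z)^2<\infty$. By Harris' inequality, it gives $\tau^3(v,w)<\infty$ for all $v,w$. It also implies that all clusters are finite at $p_c$. Indeed, on an amenable graph an infinite cluster would be unique and force $\inf\tau>0$ [LP16], and the nonamenable case is [BLPS99].

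For $p<p_c$, $k\ge1$ and $v\in V$, define a measure on configurations $\omega$ with $k$ *marks* by
$$\mu_v^k[f]=\chi^{1-2k}\,\mathbb E_p\Big[\sum_{x_1,\dots,x_k\in K_v}f(\omega,x_1,\dots,x_k)\Big].$$
We omit the index $v=o$ and the exponent $k=1$. Thus $\mu$ is the law of the size-biased cluster with a uniform mark. The mass of $\mu^k_v$ is at most $(2k-3)!!$.

Put $M=|K_v|/\chi^2$. If an event $A$ involves only $j$ of the marks, the Cauchy–Schwarz inequality gives
$$\mu_v^k(A)=\mu_v^j[M^{k-j}\mathbb 1_A]\le C_k\,\mu_v^j(A)^{1/2}. \tag{1}$$
The same argument applies to products of such measures.

The *backbone* $\mathfrak B$ is the set of vertices lying on an open simple path from $v$ to a mark. The BK inequality gives
$$\mu_v(z\in\mathfrak B)\le\tau(v,z),\qquad \mu_v(z\in K_v)\le\tau^2(v,z). \tag{2}$$

### 2.3. Bridges near the root

For finite $W\subset V$, let $\mathsf{Cut}(W,L)$ be the event that there is an edge $g$ such that, once $g$ is closed, every cluster meeting $W$ is contained in $B_L$. This is a cylinder event. It increases with $L$, and it does not depend on the edges with both endpoints in $W$.

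Let $v\in W$. A marked configuration is *$(W,L)$-regular* if $\mathsf{Cut}(W,L)$ holds and no mark lies in $B_L$. In that case $g$ is a bridge of $K_v$. Its *near side* contains $v$ and lies in $B_L$. Its *far side* contains all the marks and does not meet $W$.

**Lemma 3.** *Let $\mathbb P_p^H$ denote percolation on a spanning subgraph $H$ of $G$. For every finite $W$,*
$$\lim_{L\to\infty}\limsup_{p\uparrow p_c}\ \sup_H\ \frac1\chi\sum_x\mathbb P^H_p\big(\{W\leftrightarrow x\}\setminus\mathsf{Cut}(W,L)\big)=0.$$
*In particular, for $v\in W$ and $k\ge1$, we have $\lim_L\limsup_p\mu_v^k(\text{not }(W,L)\text{-regular})=0$.*

*Proof.* Let $K_W$ be the union of the clusters meeting $W$. Let $Y$ count the vertices joined to $W$ by two edge-disjoint open paths, including the vertices of $W$. The variable $Y$ is increasing, and $\mathbb E_{p_c}Y\le\sum_a(\sum_{w\in W}\tau(w,a))^2<\infty$.

Suppose that $x\leftrightarrow W$ and that $x$ is not counted by $Y$. By Menger's theorem, some open edge separates $W$ from $x$. Let $g=(a,b)$ be the first such edge on a simple path from $W$ to $x$, and close it. In the new configuration $a$ is counted by $Y$, since otherwise an earlier edge would separate $W$ from $x$. Also $b\leftrightarrow x$ off $K_W$. If $\mathsf{Cut}(W,L)$ failed, then still $K_W\not\subset B_L$.

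Given $K_W$, the sum over $x$ contributes at most $\chi$. The supremum in the statement is therefore at most
$$\chi^{-1}\mathbb E_{p_c}Y+\beta_c\Delta\,\mathbb E_{p_c}\big[Y\,\mathbb 1\{K_W\not\subset B_L\}\big].$$
Dominated convergence proves the first claim. The second follows from (1) and $\mu_v(x_1\in B_L)\le|B_L|/\chi$. ∎

## 3. A stationary chain along the spine

### 3.1. Infinite clusters

Let $\Omega_\infty$ be the set of configurations that have an infinite cluster and belong to $\bigcup_L\mathsf{Cut}(W,L)$ for every finite $W$. This set is stable under changing the state of an edge, because both endpoints can be added to $W$.

In $\Omega_\infty$ the infinite cluster is unique, and we call it $K_\infty$. For $v\in K_\infty$, infinitely many edges separate $v$ from infinity, as one sees by enlarging $W$. They occur in the same order on every infinite open simple path from $v$, and form the *spine* of $v$. Let $\mathfrak B_v$ be the set of vertices on these paths.

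For a measure $J$ on $\Omega_\infty$, write $J_v$ for its restriction to $\{v\in K_\infty\}$. We call $J$ *admissible* if:

- **(A1)** $J$ is invariant under automorphisms, and $J_o$ is finite.
- **(A2)** For every edge $e$, opening $e$ multiplies the measure of any subset of $\{\omega_e=0\}$ by $\beta_c$.
- **(A3)** For some $C$ and all $v,z$, we have $J_v(z\in\mathfrak B_v)\le C\tau(v,z)$ and $J_v(z\in K_\infty)\le C\tau^2(v,z)$.

A sum of two admissible measures is admissible. By (A3), every $S\subset V$ satisfies
$$J_v(v\not\leftrightarrow\infty\text{ off }S)\le C\sum_{z\in S}\tau(v,z). \tag{3}$$

With $x_0=v$, the *macroscopic data* of a marked cluster are
$$\Xi=\Big(\big(\rho(x_i,x_j)/\chi\big)_{0\le i,j\le k},\ M,\ \max_{y\in K_v}d(v,y)/\chi\Big).$$

**Lemma 4.** *Let $F\ge0$ be a bounded Lipschitz function of $\Xi$ that vanishes for large $M$. Every sequence $p\uparrow p_c$ has a subsequence along which, for some admissible $J$ and every $v$, the measures $\mu_v^k[F(\Xi);\omega\in\cdot\,]$ converge weakly on $\{0,1\}^E$ to $J_v$.*

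*Proof.* By compactness we may assume that there is a limit $J_v$ for every $v$. By Lemma 3, it is carried by $\Omega_\infty\cap\{v\in K_\infty\}$.

On the event that a given path from $v$ to $w$ is open, the measures $\mu_v^k$ and $\mu_w^k$ coincide, and the two values of $\Xi$ differ by $O(1/\chi)$. Hence $J_v=J_w$ on $\{v\leftrightarrow w\}$. The $J_v$ are therefore restrictions of a single measure $J$, which satisfies (A1).

For (A2), fix $e$ and $v$. Let $W$ consist of $v$ and the endpoints of $e$, and put
$$A_L=\mathsf{Cut}(W,L)\cap\{v\leftrightarrow V\setminus B_L\text{ without using }e\}.$$
This cylinder event does not depend on $\omega_e$. On it, changing $\omega_e$ alters only the near side of the bridge $g$. It leaves $K_v\setminus B_L$ unchanged and, for marks outside $B_L$, changes $\Xi$ by $O_L(1/\chi)$. So for any cylinder function $f$ not depending on $\omega_e$,
$$\mu_v^k\big[F(\Xi)\,f\,\mathbb 1_{A_L}(\omega_e-p)\big]\to0,\qquad\text{whence}\qquad J_v\big[f\,\mathbb 1_{A_L}(\omega_e-p_c)\big]=0.$$
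Letting $L\to\infty$ proves (A2) on the event $\{v\leftrightarrow\infty\text{ without using }e\}$. These events do not depend on $\omega_e$, and they cover $\Omega_\infty$ as $v$ varies.

For (A3), note that $\mu_v^k[F\mathbb 1_A]\le C\mu_v(A)$ whenever $A$ involves only $\omega$ and $x_1$. The set $\{v\leftrightarrow z\}$ is open, so the second bound follows from (2). For the first, consider the cylinder event that $\mathsf{Cut}(\{v,z\},L)$ holds and that an open simple path from $v$ visits $z$ and then leaves $B_L$. This path crosses $g$ after visiting $z$. If $x_1\notin B_L$, it can be continued from $g$ to $x_1$ inside the far side. By (2), the event has $J_v$-measure at most $C\tau(v,z)$. Let $L\to\infty$. ∎

### 3.2. The chain

Fix a nonzero admissible measure $J$. For $\omega_1\in\Omega_\infty$ and $v\in V$, put
$$D(v,\omega_1)=\{\omega_2\in\Omega_\infty:\ v\leftrightarrow\infty\text{ in }\omega_2\text{ off }K_\infty(\omega_1)\}.$$
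The state space $\mathcal X$ consists of the triples $(e,\omega_1,\omega_2)$ in which $e=(e^-,e^+)$ is an oriented edge, $e^-\in K_\infty(\omega_1)$ and $\omega_2\in D(e^+,\omega_1)$. Such a triple describes two disjoint infinite clusters facing each other across $e$. Note that $e$ is closed in $\omega_1$.

Let $Q$ be the restriction to $\mathcal X$ of (counting measure) $\otimes\, J\otimes J$. Let $\pi$ be the restriction of $Q$ to $\{e^+=o\}$. It is finite by (A1).

The map $\Theta_n$ moves $n$ steps along the spine of $\omega_1$, as follows.

1. Let $b$ be the $n$-th edge of the spine of $e^-$ in $\omega_1$. It splits $K_\infty(\omega_1)$ into a finite part $U$ and an infinite part $K'$. Orient it so that $b^+\in U$.
2. Exchange $\omega_1$ and $\omega_2$ on the set $E_U$ of edges having an endpoint in $U$ and none in $K'$. This set contains $e$ but not $b$.
3. Close $b$ in the first configuration, and open $e$ in the second.

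Call the result $\Theta_n(e,\omega_1,\omega_2)=(b,\omega_1',\omega_2')$.

**Lemma 5.** *The map $\Theta_n$ sends $\mathcal X$ into itself. If a bounded measurable function $\varphi$ is invariant, $Q$-almost everywhere, under each automorphism, then $\pi[\varphi\circ\Theta_n]=\pi[\varphi]$.*

*Proof.* The only edge touching $K'$ that changes in the first configuration is $b$. Hence $K_\infty(\omega_1')=K'\ni b^-$. In $\omega_2'$ one can go from $b^+$ to $e^-$ inside $U$, cross $e$, and follow the original path from $e^+$ to infinity. This avoids $K'$, so the image lies in $\mathcal X$.

In the open subgraph of $\omega_2'$ induced on $V\setminus K'$, the only edge leaving $U$ is $e$. Exactly $n-1$ edges of $U$ separate $b^+$ from $e^-$. Thus $e$ is the $n$-th edge separating $b^+$ from infinity in this subgraph, and $U$ is its finite side. We can recover $e$, $U$ and $E_U$ from the image, so $\Theta_n$ is injective.

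Split $\mathcal X$ into countably many pieces according to $e$, $b$, $E_U$ and the states of both configurations on $E_U$. On each piece, $\Theta_n$ is a fixed finite modification that opens as many edges as it closes. By (A2), it maps $Q$ to the restriction of $Q$ to $\Theta_n(\mathcal X)$.

Finally, $\Theta_n$ commutes with automorphisms. For $\varphi\ge0$, transporting mass from $e^+$ to $b^+$ gives
$$\pi[\varphi\circ\Theta_n]=Q[\varphi\circ\Theta_n;\ b^+=o]\le\pi[\varphi].$$
The same inequality for $\sup\varphi-\varphi$ gives equality. ∎

**Proposition 6.** *The measure $\pi$ is nonzero. If an event $A\subset\Omega_\infty$ is invariant, up to $J$-null sets, under every automorphism and every change of one edge, then $J(A)=0$ or $J(A^c)=0$.*

*Proof.* Put $m(v,\omega_1)=\min\{J(D(v,\omega_1)\cap A),\,J(D(v,\omega_1)\setminus A)\}$. We first show that
$$m(e^+,\omega_1)=0\quad\text{for every oriented edge }e\text{ and }J_{e^-}\text{-almost every }\omega_1. \tag{4}$$
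By invariance we may take $e^+=o$.

Let $f_r(v,\omega)\in[0,1]$ be the conditional probability of $A$ under $J_v$ given the edges inside $B_r(v)$, set to $0$ on null atoms. Define
$$\varphi_r(e,\omega_1,\omega_2)=|\mathbb 1_A(\omega_2)-f_r(e^+,\omega_2)|.$$
Martingale convergence gives $\pi[\varphi_r]\to0$ as $r\to\infty$. Lemma 5 gives $\pi[\varphi_r\circ\Theta_n]=\pi[\varphi_r]$ for every $n$.

Fix $r$ and $(e,\omega_1)$, and let $b_n$ be the $n$-th spine edge. Since $\omega_2'$ is a finite modification of $\omega_2$, for almost every $\omega_2$ we have
$$\varphi_r\circ\Theta_n=|\mathbb 1_A(\omega_2)-Y_n(\omega_2)|,\qquad\text{where }Y_n(\omega_2)=f_r(b_n^+,\omega_2').$$
The function $Y_n$ depends only on the edges inside $B_r(b_n^+)$, and $b_n^+\to\infty$. Set $y_n=\mathbb E_{p_c}Y_n$. We claim that every fixed event $A'$ satisfies
$$J_o[\mathbb 1_{A'}Y_n]-J_o(A')\,y_n\xrightarrow[n\to\infty]{}0. \tag{5}$$
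By approximation, it suffices to treat cylinder events. For large $n$, the event $A'_n=A'\cap\{o\leftrightarrow\infty\text{ off }B_r(b_n^+)\}$ then does not depend on the edges inside that ball. So (A2) gives $J[\mathbb 1_{A'_n}Y_n]=J(A'_n)y_n$. Moreover $J_o(A'\setminus A'_n)\to0$ by (3), since $\tau(o,z)\to0$ as $z\to\infty$. This proves (5).

Apply (5) to $D\cap A$ and $D\setminus A$, where $D=D(o,\omega_1)$. As $n\to\infty$,
$$\int_D|\mathbb 1_A-Y_n|\,dJ=(1-y_n)J(D\cap A)+y_nJ(D\setminus A)+o(1)\ \ge\ m(o,\omega_1)+o(1).$$
By Fatou's lemma, $\sum_{v\sim o}\int m(o,\omega_1)\,J_v(d\omega_1)\le\pi[\varphi_r]$. Letting $r\to\infty$ proves (4).

Now suppose that $A$ and $A^c$ both have positive measure. By invariance, $a=\min\{J_v(A),J_v(A^c)\}$ is positive and independent of $v$. By (3) and (A3),
$$\int J_v\big(D(v,\omega_1)^c\big)\,J_o(d\omega_1)\le C\tau^3(o,v)\xrightarrow[v\to\infty]{}0. \tag{6}$$
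For some $v$, the integrand is thus smaller than $a$ on a set of $\omega_1$ of positive measure. On that set $m(v,\omega_1)>0$, and in particular $v\notin K_\infty(\omega_1)$.

Follow a path of $G$ from $v$ until it first hits $K_\infty(\omega_1)$, its last step going from $e^+$ to $e^-$. Open all the other edges of this path in $\omega_2$. This maps $D(v,\omega_1)$ into $D(e^+,\omega_1)$. It preserves $A$ and $A^c$ up to null sets, and it preserves positivity of measure by (A2). Hence $m(e^+,\omega_1)>0$, contradicting (4).

The same use of (6), without $A$, gives $J(D(e^+,\omega_1))>0$ for some $e$ and a set of $\omega_1$ of positive $J_{e^-}$-measure. Thus $\pi\ne0$. ∎

**Proposition 7.** *There is a unique admissible measure $\mathbf I$ for which $\mathbf I_o$ is a probability measure. For every $k\ge1$, $v\in V$, bounded Lipschitz $F$ and continuous $f:\{0,1\}^E\to\mathbb R$,*
$$\mu_v^k[F(\Xi)f(\omega)]=\mu^k[F(\Xi)]\;\mathbf I_v[f]+o(1).$$

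*Proof.* If $J,J'$ are nonzero and admissible, the density $dJ/d(J+J')$ is invariant under automorphisms by (A1), and under edge changes by (A2). Proposition 6 for $J+J'$ shows that it is constant. All nonzero admissible measures are therefore proportional.

One exists by Lemma 4, with $k=1$ and $F=1$ on $\{M\le2\}$, because $\mu[M]\le1$. For $F$ as in Lemma 4, each subsequential limit is a multiple of $\mathbf I_v$, and total mass identifies the multiple. The general case follows by linearity and the bound $\mu^k(M>t)\le C_k/t$. ∎

### 3.3. Gluing large clusters

Fix a finite set $S$ and vertices $v_1,\dots,v_m\notin S$. Given configurations $\omega_1,\dots,\omega_m$, define $\mathcal C_i$ successively as the cluster of $v_i$ in $\omega_i$ off $S\cup\mathcal C_1\cup\dots\cup\mathcal C_{i-1}$. It is empty if $v_i$ belongs to this set. Put
$$q(S;v_1,\dots,v_m)=\mathbf I_{v_1}\otimes\dots\otimes\mathbf I_{v_m}(\mathcal C_1,\dots,\mathcal C_m\text{ are all infinite}).$$
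For integers $k_i\ge1$ and bounded Lipschitz functions $F_i$, define on finite rooted connected graphs
$$\Phi_i(\mathcal C,x_0)=\chi^{1-2k_i}\sum_{x_1,\dots,x_{k_i}\in\mathcal C}F_i\Big(\big(\rho_{\mathcal C}(x_a,x_b)/\chi\big)_{0\le a,b\le k_i}\Big).$$
Let $K_v^S$ be the cluster of $v$ off $S$.

**Proposition 8.** *We have*
$$\mathbb E_p\Big[\mathbb 1\{K^S_{v_1},\dots,K^S_{v_m}\text{ are disjoint}\}\prod_i\Phi_i(K^S_{v_i},v_i)\Big]=q(S;v_1,\dots,v_m)\prod_i\mu^{k_i}[F_i]+o(1).$$
*The left side is bounded uniformly in $p$, $S$ and the $v_i$.*

*Proof.* We may assume $F_i\ge0$. Reveal the clusters one after another. The left side becomes the integral, under $\bigotimes_i\mu_{v_i}^{k_i}$, of
$$\prod_i\mathbb 1\{\text{the marks of }\omega_i\text{ lie in }\mathcal C_i\}\;F_i(\text{rescaled distances in }\mathcal C_i).$$
This gives the uniform bound.

Choose $r$ such that $B_r$ contains $S$ and the $v_i$, and consider two conditions.

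- (i) For $j<i$, the backbone of $\omega_i$ meets $K_{v_j}(\omega_j)$ only inside $B_r$.
- (ii) Every marked configuration is $(B_r,L)$-regular.

With one mark in each configuration, (2) bounds the measure of the failure of (i) by
$$\sum_{j<i}\sum_{z\notin B_r}\tau(v_i,z)\tau^2(z,v_j),$$
which is the tail of a convergent series. By (1) and Lemma 3, the two conditions therefore hold outside a set of arbitrarily small measure, on taking $r$ large, then $L$ large, then $p$ close to $p_c$.

Assume (i) and (ii), and let $w_i$ be the far endpoint of the bridge provided by (ii). Every open simple path from $w_i$ to a mark lies in the far side and in the backbone. It thus avoids $S$ and all $\mathcal C_j$ with $j<i$. Consequently, the marks lie in $\mathcal C_i$ if and only if $\mathcal C_i\not\subset B_L$.

In that case $\mathcal C_i$ also contains every open simple path between two marks. Indeed, joining $w_i$ to such a path at its first hitting point covers it by two simple paths from $w_i$ to marks. By (D1) and (D2), the distance matrices in $\mathcal C_i$ and in $K_{v_i}(\omega_i)$ differ by $O_L(1)$. We may thus replace the integrand by
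$$h_L(\omega_1,\dots,\omega_m)\prod_iF_i\big(\text{rescaled distances in }K_{v_i}(\omega_i)\big),\qquad h_L=\mathbb 1\{\mathcal C_i\not\subset B_L\text{ for all }i\}.$$

The function $h_L$ is continuous at every point of $\Omega_\infty^m$. To see this, note that on $\mathsf{Cut}(\{v_i,z\},L')$ all open simple paths from $v_i$ to $z$ stay in $B_{L'}$. By induction on $i$, each $\mathbb 1\{z\in\mathcal C_i\}$ is then constant near such a point, and $h_L$ depends on finitely many of these indicators.

By Proposition 7, the new integral equals $(\bigotimes_i\mathbf I_{v_i})[h_L]\prod_i\mu^{k_i}[F_i]+o(1)$. The first factor decreases to $q(S;v_1,\dots,v_m)$ as $L\to\infty$. ∎

### 3.4. The law of large numbers along the spine

Take $J=\mathbf I$ in Section 3.2 and set
$$\kappa=\beta_c\,\pi(\mathcal X)=\beta_c\sum_{v\sim o}q(\varnothing;v,o)\in(0,\infty). \tag{7}$$
Transport mass from $o$ to the far endpoint of each bridge separating it from the mark $x$, and close that bridge. By Proposition 8,
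$$\frac{\mu[N(o,x)]}{\chi}=\frac{\beta}{\chi^2}\sum_{v\sim o}\mathbb E_p\big[|K_v|\,|K_o|\,\mathbb 1\{v\not\leftrightarrow o\}\big]\longrightarrow\kappa.$$
Russo's formula reads $\chi'=\chi\,\mu[N(o,x)]/p$. It passes from finite subgraphs to $G$ by dominated convergence, since $\mathbb E_p|K|^2<\infty$. Hence $-(1/\chi)'\to\kappa/p_c$, and
$$\chi(p)\sim\frac{p_c}{\kappa(p_c-p)}. \tag{8}$$

An *$m$-junction* $\mathsf j$ consists of the following data:

- a finite connected subgraph $\mathcal C\ni o$ of $G$;
- vertices $a_1=o,a_2,\dots,a_m$, not necessarily distinct, in one bead of $\mathcal C$;
- distinct vertices $v_1,\dots,v_m\notin\mathcal C$ with $v_i\sim a_i$.

Put $w_p(\mathsf j)=\beta^m\,\mathbb P_p(K=\mathcal C)$. This is the probability that the open edges touching $\mathcal C$ are exactly those of $\mathcal C$ and the $m$ edges $a_iv_i$. Put also $q(\mathsf j)=q(\mathcal C;v_1,\dots,v_m)$.

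A $2$-junction describes one step between consecutive bridges. On $2$-junctions, define
$$\varpi(\mathsf j)=\frac{w_{p_c}(\mathsf j)\,q(\mathsf j)}{\kappa},\qquad c_{\rm geo}=\varpi\big[1+d_{\mathcal C}(o,a_2)\big],\qquad c_{\rm res}=\varpi\big[1+R_{\mathcal C}(o,a_2)\big]. \tag{9}$$

**Proposition 9.** *The measure $\varpi$ is a probability measure, and $1\le c_{\rm res}\le c_{\rm geo}<\infty$. If $\mathcal E$ is exponential with mean $\kappa$, then under $\mu$*
$$\chi^{-1}\big(N(o,x),\,d(o,x),\,R(o,x)\big)\xrightarrow{(d)}\mathcal E\cdot(1,c_{\rm geo},c_{\rm res}).$$

*Proof.* Let $Y'$ count the pairs $(a,z)$ for which there are edge-disjoint open paths from $o$ to $z$, from $z$ to $a$, and from $a$ to $o$. It is increasing, and $\mathbb E_{p_c}Y'\le\tau^3(o,o)$. A vertex $a$ in the bead of $o$ belongs to at least $1+d(o,a)$ such pairs. Hence, uniformly in $p\le p_c$,
$$\sum_{\mathsf j:\,|\mathcal C|>L}w_p(\mathsf j)\big(1+d_{\mathcal C}(o,a_2)\big)\le\beta_c^2\Delta^2\,\mathbb E_{p_c}\big[Y'\mathbb 1\{|K|>L\}\big]\xrightarrow[L\to\infty]{}0. \tag{10}$$
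In particular $c_{\rm geo}<\infty$.

Let $g_1,\dots,g_N$ be the successive bridges from $o$ to $x$, oriented towards $x$, and put $t_i=\rho(g_i^+,x)$. Let $\mathsf j_i$ be the piece of $K$ between $g_i$ and $g_{i+1}$, seen from $g_i^+$. By (D1), $t_i-t_{i+1}=\rho(\mathsf j_i)$, where $\rho(\mathsf j)=|\lambda|+\rho_{\mathcal C}(o,a_2)$.

Let $F$ be bounded and Lipschitz. Let $h_p$ be isomorphism-invariant functions of a junction that converge pointwise to $h$ and satisfy $0\le h_p\le C(1+d_{\mathcal C}(o,a_2))$. Transporting mass from $o$ to $g_i^+$ gives
$$
\begin{aligned}
\frac1\chi\,\mu\Big[\sum_{i=1}^{N-1}h_p(\mathsf j_i)F\Big(\frac{t_{i+1}}\chi\Big)\Big]
&=\sum_{\mathsf j}w_p(\mathsf j)h_p(\mathsf j)\,\mathbb E_p\Big[\mathbb 1\{K^{\mathcal C}_{v_1}\cap K^{\mathcal C}_{v_2}=\varnothing\}\frac{|K^{\mathcal C}_{v_1}|}{\chi^2}\sum_{x\in K^{\mathcal C}_{v_2}}F\Big(\frac{\rho(v_2,x)}\chi\Big)\Big]\\
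&=\kappa\,\varpi[h]\;\mu\big[F(\rho(o,x)/\chi)\big]+o(1).
\end{aligned}
\tag{11}
$$
The second line follows from Proposition 8 and (10). With $h_p=F=1$ the left side tends to $\kappa$, so $\varpi$ has mass $1$.

Now take $F(t)=\exp(-t)$ and $h_p=\chi(1-\exp(-\rho(\mathsf j)/\chi))$. The left side of (11) telescopes to
$$\mu\big[\exp(-t_N/\chi)-\exp(-t_1/\chi);\ N\ge1\big].$$
By Lemma 3, $N\ge1$ with probability tending to one, and $\rho(o,g_1^+)$ is tight. By mass transport, $(K,o,x)$ and $(K,x,o)$ have the same law up to isomorphism, so $t_N$ is tight too.

With $\psi=\mu[\exp(-\rho(o,x)/\chi)]$, equation (11) becomes $1-\psi=\kappa\varpi[\rho]\,\psi+o(1)$. Thus
$$\psi\longrightarrow\frac1{1+\kappa(\lambda_1+\lambda_2c_{\rm geo}+\lambda_3c_{\rm res})}.$$
Since the $\lambda_i\geq 0$ are arbitrary, this identifies the joint Laplace transform of the limit. ∎

## 4. Convergence towards the Brownian CRT

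### 4.1. The Gromov–Hausdorff–Prokhorov topology

Consider two rooted compact metric spaces carrying probability measures. Embed them isometrically in a common space, and add the distance between the roots, the Hausdorff distance between the images and the Prokhorov distance between the measures. The infimum over embeddings is the Gromov–Hausdorff–Prokhorov (GHP) distance.

A *$k$-shape* is a non-plane tree with a root of degree one, $k$ other leaves labelled $1,\dots,k$, and all remaining vertices of degree three. It has $2k-1$ edges. We use the following description of the CRT [Al93]. In $2\cdot\mathcal T_{\mathbf e}$, the root and $k$ independent uniform points span a $k$-shape with edge lengths. For each shape, the density of these lengths is
$$s\exp(-s^2/2),\qquad s=\ell_1+\dots+\ell_{2k-1}. \tag{12}$$

### 4.2. Two estimates

**Lemma 10.** *Fix a finite set $E_0\subset E$. For $p$ close to $p_c$ and every event $A$ determined by $K$ and the states of the edges of $E_0$,*
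$$\big|\mathbb P_p(A)^{1/2}-\mathbb P_{p_c}(A)^{1/2}\big|\le C\chi^{-1/2}.$$

*Proof.* Reveal $E_0$, and then explore $K$ one edge at a time. Under $\mathbb P_p$, the mean number of revealed edges is at most $|E_0|+\Delta\chi$. By the chain rule, the law of the outcome under $\mathbb P_p$ has relative entropy at most $C(p_c-p)^2\chi$ with respect to its law under $\mathbb P_{p_c}$. By (8), this is at most $C/\chi$. For discrete laws $P,P'$, relative entropy dominates $\sum(\sqrt P-\sqrt{P'})^2$, which dominates $(\sqrt{P(A)}-\sqrt{P'(A)})^2$. ∎

Taking $\chi=\sqrt n$ and using Markov's inequality, we recover $\mathbb P_{p_c}(|K|\ge n)\le Cn^{-1/2}$. Write $B_K(y,r)$ for balls in $(K,d)$.

**Lemma 11.** *For every $\delta>0$,*
$$\lim_{\eta\to0}\limsup_{p\uparrow p_c}\mu\Big(\min_{y\in K}|B_K(y,\delta\chi)|\le\eta|K|\Big)=0,\qquad \lim_{\eta\to0}\limsup_{p\uparrow p_c}\mu(M\le\eta)=0.$$

*Proof.* We begin with the argument of [KN09]. Consider the event that the intrinsic sphere of radius $r$ around a vertex is nonempty and that the ball of radius $r$ has at most $m$ vertices. Let $\mathfrak p(r,m)$ be the supremum of its probability over all subgraphs of $G$, all vertices and all $p\le p_c$. Set $\mathfrak p(r)=\mathfrak p(r,\infty)$.

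On the event defining $\mathfrak p(3r,m)$, some sphere of radius $j\in[r,2r]$ is nonempty and has at most $m/r$ vertices. Explore up to the first such $j$, revealing only edges touching the ball of radius $j-1$. One vertex of this sphere must then reach distance $r$ in the graph with that ball removed. Hence $\mathfrak p(3r,m)\le(m/r)\,\mathfrak p(r)^2$, and
$$\mathfrak p(3r)\le Cm^{-1/2}+(m/r)\,\mathfrak p(r)^2.$$
For a large constant $a$, the choice $m=r^2/(6a)$ shows that $\mathfrak p(r)\le a/r$ implies $\mathfrak p(3r)\le a/(3r)$. By induction and monotonicity,
$$\mathfrak p(r)\le C/r,\qquad \mathfrak p(3r,m)\le Cm/r^3. \tag{13}$$

Let $r=\lceil\delta\chi\rceil$. For $u\in K$, remove $B_K(o,d(o,u)-1)$. Call $u$ *thin* if, in what remains, its sphere of radius $3r$ is nonempty and its ball of radius $3r$ has at most $\eta\chi^2$ vertices. Exploring $K$ level by level, the mean number of thin vertices under $\mathbb P_p$ is at most $\chi\,\mathfrak p(3r,\eta\chi^2)$.

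Let $A$ be the event that some $y$ satisfies $d(o,y)\ge4r$ and $|B_K(y,7r)|\le\eta\chi^2$. On $A$, the vertices of a geodesic from $o$ to $y$ at distance between $3r$ and $4r$ from $y$ are thin. By Markov's inequality and (13), $\mathbb P_p(A)\le C\eta/(\delta^4\chi)$. Therefore
$$\mu\big(A\cup\{M>\eta^{-1/2}\}\big)\le\eta^{-1/2}\chi\,\mathbb P_p(A)+\eta^{1/2}\le(C\delta^{-4}+1)\,\eta^{1/2}.$$
Every ball of radius $15r$ either equals $K$ or contains some $B_K(y,7r)$ with $d(o,y)\ge4r$. Outside the last event it thus has at least $\eta^{3/2}|K|$ vertices, for $\eta\le1$. As $\delta$ is arbitrary, the first claim follows.

For the second, write $\mu(M\le\eta)\le\mu(d(o,x)<r)+\eta\chi\,\mathfrak p(r)$. Use (13) and Proposition 9, letting $\eta\to0$ and then $\delta\to0$. ∎

### 4.3. Branch points

Three vertices of a finite cluster have a median bead in the tree of bridges. Remove all bridges that separate two of them. The component containing the median bead is their *core*.

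**Lemma 12.** *We have*
$$\lim_{L\to\infty}\limsup_{p\uparrow p_c}\mu^2\big(\text{the core of }o,x_1,x_2\text{ has more than }L\text{ vertices or contains one of them}\big)=0.$$

*Proof.* Some vertex $u$ is joined to the three points by edge-disjoint open paths. No bridge separates $u$ from two of the points, so $u$ is in the median bead. Transport mass to $u$. It then suffices to work under the measure
$$\chi^{-3}\sum_{y_1,y_2,y_3}\mathbb P_p\big(\,\cdot\ ;\ o\text{ is joined to }y_1,y_2,y_3\text{ by edge-disjoint open paths }\gamma_1,\gamma_2,\gamma_3\big),$$
and to show that, outside a set of small measure, the core lies in $B_L$ and no $y_i$ does. By BK, the event that some $y_i$ lies in $B_L$ has measure at most $3|B_L|/\chi$, and we discard it.

Fix $r<L$ and put $W=B_{r+1}$. Let $\tilde\omega$ be $\omega$ with all edges touching $B_r$ closed. The cluster $D_i$ of $y_i$ in $\tilde\omega$ meets $W$.

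Suppose that two of the $D_i$ coincide. Then an open path off $B_r$ joins two of the $\gamma_i$. A shortest such path, possibly of length zero, uses no edge of any $\gamma_i$. By BK, this case has measure at most
$$3\sum_{z,z'\notin B_r}\tau(o,z)\tau(z,z')\tau(z',o),$$
which is small for large $r$.

Suppose now that the $D_i$ are distinct. Let $\tilde\omega_i$ be $\tilde\omega$ with all edges touching the other two clusters closed. Given those two clusters, $\tilde\omega_i$ is percolation on a subgraph of $G$. The sum over their two marks contributes at most $(|W|\chi)^2$, by BK. By Lemma 3, all three $\tilde\omega_i$ therefore lie in $\mathsf{Cut}(W,L)$, except on a set whose measure vanishes as $p\uparrow p_c$ and then $L\to\infty$.

In that case $D_i$ has a bridge $g_i$ whose far side contains $y_i$ and avoids $W$. Restoring the edges touching $B_r$ does not affect that side. So $g_i$ separates $y_i$ from the other two points in $\omega$. Once $g_1,g_2,g_3$ are closed, every cluster meeting $W$ lies in $B_L$. The core contains $o$, so it lies in $B_L$. ∎

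**Proposition 13.** *There is $\sigma\in(0,1]$ such that, for every $k\ge1$ and every bounded continuous $F$,*
$$\mu^k\Big[F\big((N(x_i,x_j)/\chi)_{0\le i,j\le k}\big)\Big]\longrightarrow\sigma^{2k-2}\sum_{k\text{-shapes }\mathsf t}\mathbb E[F(\mathsf D_{\mathsf t})]. \tag{14}$$
*Here $\mathsf D_{\mathsf t}$ is the distance matrix of the root and leaves of $\mathsf t$ when the edges have independent exponential lengths of mean $\kappa$.*

*Proof.* Define
$$\sigma^2=\sum_{3\text{-junctions }\mathsf j}w_{p_c}(\mathsf j)\,q(\mathsf j), \tag{15}$$
and let $\sigma_L^2$ be the finite sum restricted to $|\mathcal C|\le L$. We argue by induction on $k$. The case $k=1$ is Proposition 9.

For $k\ge2$, consider the last bead common to the paths from $o$ to all the marks. Let $A_L$ be the event that three bridges incident to this bead cut $K$ into four parts, as follows. The part containing the bead has at most $L$ vertices. The others contain respectively $o$, the marks indexed by some $I\ni1$, and the marks indexed by $I^c\ne\varnothing$. Such a decomposition is unique.

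This bead is the median of $o,x_i,x_j$ for some $i\ne j$. If their core has at most $L$ vertices and contains neither $o$ nor any mark, then $A_L$ holds. A further mark falls in a core of size at most $L$ with measure $O(L/\chi^2)$. Hence Lemma 12 and (1) give $\lim_L\limsup_p\mu^k(A_L^c)=0$.

On $A_L$, transport mass from $o$ to the vertex at which paths from $o$ enter the bead. We obtain a sum over $I$ and over $3$-junctions with $|\mathcal C|\le L$. Each term is $w_p(\mathsf j)$ times an expectation over three disjoint clusters off $\mathcal C$, carrying $1$, $|I|$ and $|I^c|$ marks. The mark of the first cluster is the former origin. The normalizations agree with Proposition 8, since
$$1+(2|I|-1)+(2|I^c|-1)=2k-1.$$

By Proposition 8 and induction, the joint measure of the three rescaled distance matrices converges to $q(\mathsf j)$ times the product of their limits. Up to an additive error of $2$ before rescaling, $N$-distances in $K$ are obtained by identifying the three roots. Every $k$-shape arises exactly once by joining an edge, a shape labelled by $I$ and a shape labelled by $I^c$.

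The contribution of $A_L$ therefore converges to the right side of (14), with one factor $\sigma^2$ replaced by $\sigma_L^2$. For $k=2$ and $F=1$, this gives $\sigma_L^2\le1$. Letting $L\to\infty$ proves (14). Finally, $\sigma^2=\lim\mu[M]$ is positive by Lemma 11. ∎

### 4.4. Proof of Theorem 1

Define
$$\mathsf{Err}(K)=\max_{x,y\in K}\Big(|d(x,y)-c_{\rm geo}N(x,y)|+|R(x,y)-c_{\rm res}N(x,y)|\Big).$$
Let $Z$ be a standard Gaussian variable independent of $\mathcal T_{\mathbf e}$.

**Proposition 14.** *Under $\mu$, with the GHP topology on the second coordinate,*
$$\Big(M,\ \big(K,d/\sqrt{|K|}\big),\ \mathsf{Err}(K)/\sqrt{|K|}\Big)\xrightarrow{(d)}\big(\sigma^2Z^2,\ c_{\rm tree}c_{\rm geo}\cdot\mathcal T_{\mathbf e},\ 0\big).$$

*Proof.* Under $\mu$, sample independent uniform vertices $x_1,x_2,\dots$ of $K$, and set $x_0=o$. The left side of (14) is then $\mu[M^{k-1}F]$.

Consider the tree $2\kappa|Z|\cdot\mathcal T_{\mathbf e}$ with $k$ uniform points, and weight its law by $(\sigma^2Z^2)^{k-1}$. By (12), each shape has edge-length density
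$$\sigma^{2k-2}\kappa^{1-2k}\,\mathbb E\Big[\frac{s}{\kappa Z^2}\exp\Big(-\frac{s^2}{2\kappa^2Z^2}\Big)\Big]=\sigma^{2k-2}\kappa^{1-2k}\exp(-s/\kappa).$$
The equality comes from differentiating $\mathbb E[\exp(-t^2/(2Z^2))]=\exp(-t)$. This is exactly the density on the right side of (14).

Let $F\ge0$ depend on the first $k$ marks. Applying (14) with $k+j$ marks, for all $j\geq0$, shows that every moment of the measure $\mu[M^{k-1}F;M\in\cdot\,]$ converges. The limiting measure has an exponential moment, so the convergence is weak. The case $k=1$, $F=1$ gives $M\to\sigma^2Z^2$. This limit has no atom at zero, so the weight $M^{k-1}$ can be removed. Thus $M$ and $(N(x_i,x_j)/\chi)_{i,j\le k}$ converge jointly to $\sigma^2Z^2$ and the sampled distances in $2\kappa|Z|\cdot\mathcal T_{\mathbf e}$.

By mass transport, each $(K,x_i,x_j)$ with $i\ne j$ has the law of $(K,o,x_1)$ up to isomorphism. Proposition 9 shows that, on the sample, $d-c_{\rm geo}N$ and $R-c_{\rm res}N$ are $o(\chi)$ in probability.

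We pass from samples to the whole cluster by the lower mass bound argument of [ALW16]. Fix $\delta>0$. By Lemma 11, for small $\eta$ and $p$ close to $p_c$, all balls of radius $\delta\chi$ have at least $\eta|K|$ vertices with probability close to one. Take a maximal set of points at mutual distances greater than $2\delta\chi$. Its Voronoi cells number at most $1/\eta$, have diameter at most $4\delta\chi$, and each contain at least $\eta|K|$ vertices.

For large $k$, uniformly in $p$, the sample meets every cell with nearly the correct frequency, with probability close to one. The sample with its empirical measure is then within GHP distance $C\delta$ of $(K,d/\chi)$. Since $N,R\le d$, the quantity $\mathsf{Err}(K)$ exceeds its value on the sample by at most $C\delta\chi$.

The CRT is compact and its measure has full support, so it too is the GHP limit of its samples. Letting $p\uparrow p_c$, then $k\to\infty$, then $\delta\to0$, we obtain
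$$\big(M,(K,d/\chi),\mathsf{Err}(K)/\chi\big)\xrightarrow{(d)}\big(\sigma^2Z^2,\ 2\kappa c_{\rm geo}|Z|\cdot\mathcal T_{\mathbf e},\ 0\big).$$
It remains to divide distances by $\sqrt M$. ∎

**Lemma 15.** *Let $A$ be an event determined by $K$ and finitely many edges. Suppose that $\mu[\mathbb 1_Af(M)]\to\alpha\,\mathbb E[f(\sigma^2Z^2)]$ for every bounded continuous $f$. Then*
$$\sqrt n\;\mathbb P_{p_c}(A,\ |K|\ge n)\xrightarrow[n\to\infty]{}\frac\alpha\sigma\sqrt{\frac2\pi}.$$

*Proof.* Fix $t>0$ and choose $p_n$ such that $\chi(p_n)=t\sqrt n$. Undoing the size bias gives
$$\sqrt n\;\mathbb P_{p_n}(A,\ |K|\ge n)=\frac1t\,\mu\big[\mathbb 1_AM^{-1};\ M\ge t^{-2}\big]\xrightarrow[n\to\infty]{}\frac\alpha t\,\mathbb E\big[(\sigma Z)^{-2};\ \sigma|Z|\ge1/t\big].$$
As $t\to\infty$, the last expression tends to $\alpha\sigma^{-1}\sqrt{2/\pi}$. By Lemma 10, replacing $p_n$ by $p_c$ changes the square root of the left side by at most $Ct^{-1/2}$. Let $n\to\infty$ and then $t\to\infty$. ∎

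*Proof of Theorem 1.* By Proposition 14, Lemma 15 applies to the following events:

- the sure event, with $\alpha=1$;
- $\{(K,d/\sqrt{|K|})\in\mathcal U\}$, where $\mathcal U$ is a continuity set for the law of $c_{\rm tree}c_{\rm geo}\cdot\mathcal T_{\mathbf e}$, with $\alpha$ the probability of $\mathcal U$ under that law;
- $\{\mathsf{Err}(K)>\varepsilon\sqrt{|K|}\}$ for $\varepsilon>0$, with $\alpha=0$.

Taking ratios proves the first convergence, and shows that $\mathsf{Err}(\mathcal K_n)/\sqrt{|\mathcal K_n|}\to0$ in probability. The joint convergence of the resistance metric follows. ∎

## 5. Applications

### 5.1. Exact asymptotics and the incipient infinite cluster

*Proof of Theorem 2.* The asymptotic for $\chi$ is (8). The one for the volume is Lemma 15 with $\alpha=1$. The first description of $\mathbf I_o$ is Proposition 7 with $k=1$ and $F=1$.

Put $c=c_{\rm tree}c_{\rm geo}$ and $H=\max\mathbf e$. By Propositions 7 and 14, the triple $(\omega,M,\mathsf{Rad}(K)/\sqrt{|K|})$ converges under $\mu$ to three independent variables, distributed as $\mathbf I_o$, $\sigma^2Z^2$ and $cH$. Apply Lemma 15 with $n$ replaced by $sn$, for $s\ge1$. Under $\mathbb P_{p_c}(\,\cdot\mid|K|\ge n)$, the triple
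$$\big(\omega,\ |K|/n,\ \mathsf{Rad}(K)/\sqrt{|K|}\big)$$
then converges to three independent variables, distributed as $\mathbf I_o$, $S$ and $cH$, where $\mathbb P(S\ge s)=s^{-1/2}$. This gives the second description of $\mathbf I_o$.

For $\eta>0$ and a cylinder event $A$, it also gives
$$r\,\mathbb P_{p_c}\big(A,\ \mathsf{Rad}(K)\ge r,\ |K|\ge\eta r^2\big)\xrightarrow[r\to\infty]{}\mathbf I_o(A)\,\frac1\sigma\sqrt{\frac2\pi}\;\mathbb E\big[\min(\eta^{-1/2},cH)\big].$$
By (13), removing the condition $|K|\ge\eta r^2$ changes the left side by at most $C\eta$. Since $\mathbb EH=\sqrt{\pi/2}$, letting $\eta\to0$ yields
$$r\,\mathbb P_{p_c}(A,\ \mathsf{Rad}(K)\ge r)\xrightarrow[r\to\infty]{}\frac c\sigma\,\mathbf I_o(A).$$
As $c/\sigma=2\kappa c_{\rm geo}/\sigma^2$, the two remaining claims follow. ∎

Taking $F=1$ in (14) gives, in addition, $\mathbb E_p|K|^k\sim(2k-3)!!\,\sigma^{2k-2}\chi^{2k-1}$ for every $k\ge1$.

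### 5.2. Random walk

Croydon [Cr18] proved the following for compact resistance metric spaces with measures of full support. If the spaces converge in the rooted GHP sense, then their Markov processes started at the roots converge in law, after suitable isometric embeddings in a common space.

Let $X^n$ be the walk on $\mathcal K_n$ that starts at $o$ and crosses each incident edge at rate $1$. Croydon's theorem, Theorem 1 and Skorokhod's representation show that
$$\big(X^n(c_{\rm tree}\,c_{\rm res}\,|\mathcal K_n|^{3/2}\,t)\big)_{t\ge0}$$
converges in this sense to Brownian motion on $\mathcal T_{\mathbf e}$. For random walks on clusters of $\mathbb Z^d$, see [RW26].

### 5.3. Extensions

Two natural strengthenings are not proved here. The first is to condition on $|K|=n$ exactly, which would require a local limit theorem. The second is to remove unimodularity. Nonunimodular transitive graphs satisfy (T) [Hu20a], but mass transport then introduces a modular weight on the branch leading to the origin. The chain of Section 3.2 would have to pair two different infinite-cluster measures.
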